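\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\n}[1]{\lVert #1\rVert}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\sumpm}{{\textstyle\sum'}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Reduced MHD system]{On the global regularity of the three-dimensional reduced magnetohydrodynamics system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The reduced magnetohydrodynamics (MHD) system of Kadomtsev, Pogutse and Strauss describes a three-dimensional plasma in a strong guide field. We prove that its solutions stay regular for all time, for data of any size, when the viscosity equals the resistivity. No dissipation along the guide field is needed. If both equations carry the same positive diffusion along the field, the result holds for arbitrary viscosity and resistivity. As an application, we obtain large global solutions of the full three-dimensional MHD system, uniformly in the strength of the guide field, and show that the reduced system approximates them for all time.
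\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper concerns the reduced magnetohydrodynamics (MHD) system
\begin{equation}\label{rmhd}
\begin{cases}
\partial_t u+(u\cdot\nabla_h)u-(b\cdot\nabla_h)b+\nabla_h\pi=V\partial_3b+\nu\Delta_hu+\kappa\partial_3^2u,\\
\partial_t b+(u\cdot\nabla_h)b-(b\cdot\nabla_h)u=V\partial_3u+\eta\Delta_hb+\kappa\partial_3^2b,\\
\nabla_h\cdot u=\nabla_h\cdot b=0,\qquad (u,b)|_{t=0}=(u_0,b_0).
\end{cases}
\end{equation}
Here $x=(x_h,x_3)$ ranges over $\Omega=\R^3$ or $\T^3$, $\nabla_h=(\partial_1,\partial_2)$ and $\Delta_h=\partial_1^2+\partial_2^2$. The unknowns $u,b:\Omega\times\R^+\to\R^2$ are the velocity and the magnetic field perpendicular to a vertical guide field, and $\pi$ is the pressure. The constant $V\in\R$ is the Alfv\'en speed, $\nu,\eta>0$ are the viscosity and the resistivity, and $\kappa\geq0$ measures diffusion along the guide field. On $\T^3$ we always assume that $u$ and $b$ have zero mean in $x_h$.

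The system was introduced in \cite{KP} and \cite{St} to describe tokamaks. It has since become the standard model of Alfv\'enic turbulence (cf. \cite{Sc}). Its energy is supercritical. For $\kappa=0$, the symmetry $(u,b)\mapsto\lambda(u,b)(\lambda x_h,\lambda^2x_3,\lambda^2t)$ multiplies the energy by $\lambda^{-2}$. For $\kappa>0$, the principal part scales like the three-dimensional Navier--Stokes system. In addition, the Lorentz force destroys the maximum principle for the vorticity.

The earlier results known to us are of three kinds.
\begin{enumerate}
\item The reduced model has been derived from compressible MHD, for local smooth solutions in \cite{Gu} and for global weak solutions in \cite{BC}.
\item Large solutions are regular in certain cases without Alfv\'en waves. If $V=\kappa=0$, then \eqref{rmhd} is a family of independent planar MHD systems, to which \cite{ST} applies. The case $V=0$, $b=0$ was used in \cite{CG} and \cite{CZ} to construct large Navier--Stokes flows.
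\item For the full MHD system, perturbations that are small relative to a guide field are global (\cite{BSS}, \cite{CL}, \cite{HXY}, \cite{WZ1}, \cite{WZ2}). In these works the two families of Alfv\'en waves separate before they can interact strongly. A recent result with horizontal dissipation, in which only part of the data is small, is \cite{LQZ}.
\end{enumerate}
In two dimensions, the large data problem with horizontal dissipation studied in \cite{CRW} was recently solved in \cite{LY}. To our knowledge, it has remained open whether large solutions of the three-dimensional system \eqref{rmhd} with $V\neq0$ stay regular.

Our approach has a parallel in the work of Yamazaki \cite{Y} on the planar MHD system with fractional dissipation (cf. \cite{CWY}, \cite{F} for later results on that system). He inserts a step between two coupled energy estimates. The induction equation is taken by itself, with the velocity as a known coefficient, and a planar product law yields an extra fraction of a derivative for $b$. This fraction lets the dissipation absorb the coupling term in the vorticity estimate. We carry out similar steps on every horizontal plane, with the Els\"asser fields $u\pm b$ serving as coefficients for one another. The new difficulty is that the coefficient is controlled only in a scale invariant norm, in which it is large. We overcome it by letting the fraction depend on the Reynolds number.

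\begin{theorem}\label{T1}
Let $\Omega=\R^3$ or $\T^3$, $\nu,\eta>0$, $V\in\R$, $\kappa\geq0$, and suppose that
\begin{equation}\label{hyp}
\nu=\eta\qquad\text{or}\qquad\kappa>0.
\end{equation}
Let $s\geq1$ and $u_0,b_0\in H^s(\Omega)$ with $\nabla_h\cdot u_0=\nabla_h\cdot b_0=0$. Then \eqref{rmhd} has exactly one global solution with
\begin{equation*}
u,b\in C([0,\infty);H^s(\Omega)),\qquad \nabla_hu,\nabla_hb\in L^2_{loc}([0,\infty);H^s(\Omega)).
\end{equation*}
If $\nu=\eta$, then for every $t>0$
\begin{equation}\label{smoothing}
\operatorname*{ess\,sup}_{x_3}\int\big(\lvert\nabla_hu\rvert^2+\lvert\nabla_hb\rvert^2\big)(x_h,x_3,t)\,dx_h\leq c(R)\,\frac{\nu}{t},
\end{equation}
where $R=\nu^{-1}\sup_{x_3}\n{(u_0,b_0)(\cdot,x_3)}_{L^2}$. The constant does not depend on $V$ or $\kappa$.
\end{theorem}

The second result concerns the full MHD system in $\R^3$, with velocity $U$ and magnetic field $He_3+B$, where $H\in\R$ is constant:
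\begin{equation}\label{mhd}
\begin{cases}
\partial_tU+(U\cdot\nabla)U-(B\cdot\nabla)B+\nabla\Pi=H\partial_3B+\nu\Delta U,\\
\partial_tB+(U\cdot\nabla)B-(B\cdot\nabla)U=H\partial_3U+\eta\Delta B,\\
\nabla\cdot U=\nabla\cdot B=0,\qquad (U,B)|_{t=0}=(U_0,B_0).
\end{cases}
\end{equation}
In the reduced description, the vertical components solve the linear system
\begin{equation}\label{par}
\begin{cases}
\partial_tu_3+u\cdot\nabla_hu_3-b\cdot\nabla_hb_3=V\partial_3b_3+\nu\Delta_hu_3,\\
\partial_tb_3+u\cdot\nabla_hb_3-b\cdot\nabla_hu_3=V\partial_3u_3+\eta\Delta_hb_3.
\end{cases}
\end{equation}
We write $\bar u=(u,u_3)$, $\bar b=(b,b_3)$, $\Lambda_h=(-\Delta_h)^{1/2}$ and $[f]_\epsilon(x)=f(x_h,\epsilon x_3)$.

\begin{theorem}\label{T2}
Let $\nu>0$. Suppose that $\nabla_h\cdot u_0=\nabla_h\cdot b_0=0$ and that $\bar u_0$, $\bar b_0$, $\Lambda_h^{-1}\bar u_0$, $\Lambda_h^{-1}\bar b_0$ belong to $H^k(\R^3)$ for every $k$. Then there are $\delta,C>0$, depending only on $\nu,\bar u_0,\bar b_0$, with the following property. Let
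\begin{equation*}
H\in\R,\qquad 0<\epsilon\leq\delta,\qquad\lvert\eta-\nu\rvert\leq\delta,
\end{equation*}
and let $U_0,B_0\in H^1(\R^3)$ be divergence-free with
\begin{equation*}
d:=\n{(U_0,B_0)-[(\bar u_0,\bar b_0)]_\epsilon}_{H^1}\leq\delta.
\end{equation*}
Then \eqref{mhd} has exactly one solution in $C([0,\infty);H^1)\cap L^2_{loc}([0,\infty);H^2)$. Moreover, \eqref{rmhd}, \eqref{par} with $V=\epsilon H$ and $\kappa=0$ has a global solution $(\bar u,\bar b)$, and
\begin{equation}\label{approx}
\sup_{t\geq0}\n{(U,B)(t)-[(\bar u,\bar b)(t)]_\epsilon}_{H^1}\leq C(d+\sqrt\epsilon).
\end{equation}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item For $\nu=\eta$, Theorem \ref{T1} covers both usual forms of the model, namely perpendicular dissipation ($\kappa=0$) and the full Laplacian ($\kappa=\nu$). We do not settle the case $\kappa=0$, $\nu\neq\eta$, for which we only have the perturbative Proposition \ref{P42}. Nor do we treat different values of $\kappa$ in the two equations.

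\item The profile in Theorem \ref{T2} has arbitrary size, and the $L^2$ norm of the data is of order $\epsilon^{-1/2}$. By \eqref{q} below, the Leray projection of $[(\bar u_0,\bar b_0)]_\epsilon$ is admissible for small $\epsilon$. For $H=0$ and $B=0$ the result is essentially that of Chemin and Gallagher \cite{CG}, whose scheme of approximation we follow. The point here is that $\delta$ is independent of $H$. Thus $\epsilon H$ may be of order one, so that the Alfv\'en time and the nonlinear time are comparable. This is the regime of critical balance \cite{GS}, which the small data results above do not reach.

\item Several other ingredients have precedents. The variables $u\pm b$ are due to Els\"asser \cite{E}. Estimates on horizontal planes combined with the maximum principle in $x_3$ appear in \cite{CZ}, and a comparison principle along the guide field is used for small data in \cite{WZ2}. The principle that an energy estimate improves by a small amount, depending on the size of the coefficients, goes back to Meyers \cite{M}; see \cite{SSSZ} for critical divergence-free drifts.
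\end{enumerate}
\end{remark}

Section 2 contains the notation and five lemmas. The two theorems are proved in Sections 3 and 4.

\section{Preliminaries}

We write $A\lesssim B$ if $A\leq cB$ for an inessential constant $c$. The space $L^p_h$ is taken in the variable $x_h$, with $x_3$ fixed, and $L^q_vL^p_h$ denotes $L^q$ in $x_3$ with values in $L^p_h$. We use the convention $\dv(f\otimes g)=\sum_i\partial_i(f_ig)$. The Leray projections in $x$ and in $x_h$ are $\PP$ and $\PP_h$. In the periodic case, the functions in Lemmas \ref{Lprod}--\ref{Ltame} have zero mean in $x_h$, and Fourier integrals are read as sums.

Put $z^\pm=u\pm b$, $z=(z^+,z^-)$ and
\begin{equation*}
L_\pm=\partial_t\mp V\partial_3-\kappa\partial_3^2,\qquad
(Dz)^\pm=\frac{\nu+\eta}{2}z^\pm+\frac{\nu-\eta}{2}z^\mp.
\end{equation*}
The matrix $D$ is symmetric, with eigenvalues $\nu$ and $\eta$. System \eqref{rmhd} becomes
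\begin{equation}\label{els}
L_\pm z^\pm+(z^\mp\cdot\nabla_h)z^\pm+\nabla_h\pi=(D\Delta_hz)^\pm,\qquad\nabla_h\cdot z^\pm=0,
\end{equation}
where $\pi=\sum_{i,j=1}^2(-\Delta_h)^{-1}\partial_i\partial_j(z^-_iz^+_j)$.

The first two lemmas are planar. The first is a case of the product law used in \cite{Y}. It follows from H\"older's inequality, the embeddings $\dot H^\gamma\hookrightarrow L^{2/(1-\gamma)}$ and $\dot H^{1-\gamma}\hookrightarrow L^{2/\gamma}$, and interpolation.

\begin{lemma}\label{Lprod}
For $0<\gamma<1$,
\begin{equation*}
\n{fg}_{L^2_h}\leq c(\gamma)\n{\Lambda_h^\gamma f}_{L^2_h}\n{g}_{L^2_h}^{\gamma}\n{\nabla_hg}_{L^2_h}^{1-\gamma}.
\end{equation*}
\end{lemma}

In the second lemma, the factor $\gamma$ on the right is what allows large data.

\begin{lemma}\label{Lcomm}
There is an absolute constant $c_0\geq1$ such that, for $0<\gamma\leq\frac14$ and all real fields $v,f\in H^2$ on $\R^2$ or $\T^2$ with $\nabla_h\cdot v=0$,
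\begin{equation*}
\Big\lvert\int(v\cdot\nabla_h)f\cdot\Lambda_h^{2\gamma}f\,dx_h\Big\rvert\leq c_0\,\gamma\,\n{v}_{L^2_h}\n{\Lambda_h^{1+\gamma}f}_{L^2_h}^2.
\end{equation*}
\end{lemma}

\begin{proof}
Call the integral $I$. Since $v$ is divergence-free, we also have $I=-\int(v\cdot\nabla_h)\Lambda_h^{2\gamma}f\cdot f\,dx_h$. Averaging the two expressions and using Plancherel's theorem, we get
\begin{equation*}
\lvert I\rvert\lesssim\iint\lvert\hat v(\xi-\zeta)\cdot\zeta\rvert\,\big\lvert\lvert\xi\rvert^{2\gamma}-\lvert\zeta\rvert^{2\gamma}\big\rvert\,\lvert\hat f(\zeta)\rvert\lvert\hat f(\xi)\rvert\,d\xi\,d\zeta.
\end{equation*}
Incompressibility gives $\hat v(\xi-\zeta)\cdot\zeta=\hat v(\xi-\zeta)\cdot\xi$. Hence the first factor is at most $\lvert\hat v(\xi-\zeta)\rvert\min\{\lvert\xi\rvert,\lvert\zeta\rvert\}$. For $0<r_1\leq r_2$ and $\theta=r_1/r_2$ we have
\begin{align*}
r_1(r_2^{2\gamma}-r_1^{2\gamma})\leq2\gamma\,r_1r_2^{2\gamma}\log\frac1\theta
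&=2\gamma(r_1r_2)^{\frac12+\gamma}\theta^{\frac12-\gamma}\log\frac1\theta\\
&\leq4\gamma(r_1r_2)^{\frac12+\gamma},
\end{align*}
because $\theta^{1/4}\log(1/\theta)\leq2$. Let $\tilde v$ and $g$ have Fourier transforms $\lvert\hat v\rvert$ and $\lvert\xi\rvert^{\frac12+\gamma}\lvert\hat f\rvert$. Then
\begin{equation*}
\lvert I\rvert\lesssim\gamma\iint\lvert\hat v(\xi-\zeta)\rvert\hat g(\zeta)\hat g(\xi)\,d\xi\,d\zeta
\lesssim\gamma\int\lvert\tilde v\rvert\lvert g\rvert^2dx_h\leq\gamma\n{v}_{L^2_h}\n{g}_{L^4_h}^2.
\end{equation*}
Finally, $\n{g}_{L^4_h}\lesssim\n{\Lambda_h^{1/2}g}_{L^2_h}=\n{\Lambda_h^{1+\gamma}f}_{L^2_h}$.
\end{proof}

For functions on $\Omega$ we set $\tn{f}_s=\n{f}_{H^s}^{1/2}\n{\nabla_hf}_{H^s}^{1/2}$.

\begin{lemma}\label{Ltame}
Let $s\geq1$. Then $\n{f}_{L^\infty_vL^4_h}\lesssim\min\{\n{f}_{H^1},\tn{f}_1\}$ and
\begin{equation}\label{tame}
\n{fg}_{H^s}\lesssim\n{f}_{L^\infty_vL^4_h}\tn{g}_s+\n{g}_{L^\infty_vL^4_h}\tn{f}_s\lesssim\tn{f}_s\tn{g}_s.
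\end{equation}
\end{lemma}

\begin{proof}
Integration in $x_3$ gives
\begin{equation*}
\n{f}_{L^\infty_vL^4_h}^4\lesssim\n{f}_{L^4}^4+\n{f}_{L^6}^3\n{\partial_3f}_{L^2}\lesssim\n{f}_{H^1}^4,
\end{equation*}
and similarly $\n{f}_{L^\infty_vL^2_h}\lesssim\n{f}_{H^1}$. We apply the latter to $f$ and $\nabla_hf$ in Ladyzhenskaya's inequality
\begin{equation}\label{lady}
\n{f}_{L^4_h}^2\lesssim\n{f}_{L^2_h}\n{\nabla_hf}_{L^2_h}
\end{equation}
and obtain the bound by $\tn{f}_1$.

Let $P_j$, $j\geq-1$, be the inhomogeneous Littlewood--Paley blocks on $\Omega$, and let $S_j=\sum_{i<j}P_i$. Then $fg=\sum_jh_j$ with $h_j=S_{j+1}f\,P_jg+S_jg\,P_jf$. The spectrum of $h_j$ lies in a ball of radius $c2^j$. As $s>0$, this implies $\n{fg}_{H^s}^2\lesssim\sum_j2^{2js}\n{h_j}_{L^2}^2$ (cf. \cite[Chapter 2]{BCD}). The $S_j$ are uniformly bounded on $L^\infty_vL^4_h$, so \eqref{lady} yields
\begin{equation*}
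\n{S_{j+1}f\,P_jg}_{L^2}^2\lesssim\n{f}_{L^\infty_vL^4_h}^2\n{P_jg}_{L^2}\n{\nabla_hP_jg}_{L^2}.
\end{equation*}
The other half of $h_j$ is symmetric. The Cauchy--Schwarz inequality in $j$ gives \eqref{tame}.
\end{proof}

Let $E^s_T$ be the space of $z\in C([0,T];H^s)$ with $\nabla_hz\in L^2(0,T;H^s)$.

\begin{lemma}\label{Lloc}
Let $\nu,\eta>0$, $V\in\R$, $\kappa\geq0$ and $s\geq1$. For horizontally divergence-free data in a ball of $H^s$, there is a common $T>0$ such that \eqref{els} has a unique solution in $E^s_T$, and the solution is a Lipschitz function of the data. On the maximal interval of existence $[0,T^*)$,
\begin{equation}\label{Hs}
\frac{d}{dt}\n{z}_{H^s}^2+\min\{\nu,\eta\}\n{\nabla_hz}_{H^s}^2\leq c(s,\nu,\eta)\n{z}_{L^\infty_vL^4_h}^4\n{z}_{H^s}^2.
\end{equation}
Consequently $T^*$ does not depend on $s$, and it is finite only if $\int_0^{T^*}\n{z}_{L^\infty_vL^4_h}^4dt=\infty$.
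\end{lemma}

\begin{proof}
The operator $V\partial_3$ is skew-adjoint and $-\kappa\partial_3^2$ is nonnegative. Hence the solution of $L_\pm z^\pm-(D\Delta_hz)^\pm=\PP_h\dv_hF^\pm$ satisfies
\begin{equation*}
\n{z}_{E^s_T}\lesssim\n{z(0)}_{H^s}+\n{F}_{L^2(0,T;H^s)}.
\end{equation*}
By Lemma \ref{Ltame} and H\"older's inequality in time,
\begin{equation*}
\n{fg}_{L^2(0,T;H^s)}\lesssim T^{1/4}\n{f}_{E^s_T}\n{g}_{E^s_T}.
\end{equation*}
The contraction principle now gives the first assertion. By the $H^s$ energy identity and \eqref{tame},
\begin{equation*}
\frac12\frac{d}{dt}\n{z}_{H^s}^2+\min\{\nu,\eta\}\n{\nabla_hz}_{H^s}^2\lesssim\n{z}_{L^\infty_vL^4_h}\n{z}_{H^s}^{1/2}\n{\nabla_hz}_{H^s}^{3/2}.
\end{equation*}
Young's inequality gives \eqref{Hs}, and Gronwall's inequality gives the last assertion.
\end{proof}

The two cases of \eqref{hyp} can be handled together by the following convention. \emph{An inequality containing $\sumpm$ is asserted for each sign $\pm$ separately if $\nu=\eta$. If $\nu\neq\eta$, then $\sumpm$ is the sum over the two signs.}

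\begin{lemma}\label{Lmax}
Assume \eqref{hyp} and let $T<\infty$. Let $f^\pm(x_3,t)\geq0$ be smooth for $0\leq t<T$, and bounded together with their derivatives on compact time intervals. Suppose that $\sumpm L_\pm f^\pm\leq A$ for a constant $A\geq0$. Then $m(t)=\sup_{x_3}(f^++f^-)(x_3,t)$ satisfies
\begin{equation*}
m(t)\leq\Gamma\,(m(0)+At),\qquad
\Gamma=\begin{cases}2&\text{if }\nu=\eta,\\ 2\exp(cV^2T/\kappa)&\text{if }\nu\neq\eta,\end{cases}
\end{equation*}
where $c$ is an absolute constant.
\end{lemma}

\begin{proof}
If $\nu=\eta$, each function $\phi=f^\pm(x_3\mp Vt,t)$ satisfies $(\partial_t-\kappa\partial_3^2)\phi\leq A$. Thus $\phi\leq m(0)+At$, also when $\kappa=0$. We add the two bounds.

If $\nu\neq\eta$, then $\kappa>0$ and
\begin{equation*}
(\partial_t-\kappa\partial_3^2)(f^++f^-)\leq A+V\partial_3(f^+-f^-),\qquad\lvert f^+-f^-\rvert\leq m.
\end{equation*}
The heat kernel is positive, and its derivative has $L^1$ norm at most $(\kappa t)^{-1/2}$. By Duhamel's formula, for $t_1\leq t$,
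\begin{equation*}
m(t)\leq m(t_1)+A(t-t_1)+2\lvert V\rvert\kappa^{-1/2}(t-t_1)^{1/2}\sup_{[t_1,t]}m.
\end{equation*}
Therefore $m(t)\leq2(m(t_1)+A(t-t_1))$ whenever $16V^2(t-t_1)\leq\kappa$. Iterating at most $1+16V^2T/\kappa$ times proves the claim.
\end{proof}

\section{Proof of Theorem 1.1}

In this section we assume \eqref{hyp}. After rescaling time and the amplitude of $z$, we may suppose that $\min\{\nu,\eta\}=1$. In the three propositions below, $T<\infty$ and $z$ is a solution of \eqref{els} that belongs to $C^\infty([0,T);H^k)$ for every $k$. With $\Gamma$ as in Lemma \ref{Lmax}, we fix any $M>0$ such that
\begin{equation}\label{M}
M^2\geq\Gamma\big(4+\n{z(0)}_{L^\infty_vL^2_h}^2\big),
\end{equation}
and we put
\begin{equation*}
\gamma=\frac{1}{2c_0M}\leq\frac14,\qquad t_0=\big(1+\n{\nabla_hz(0)}_{L^\infty_vL^2_h}^2\big)^{-1},\qquad\tau=t+t_0.
\end{equation*}
We shall estimate the following functions of $(x_3,t)$:
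\begin{equation*}
X^\pm=\n{z^\pm}_{L^2_h}^2,\qquad N^\pm=\n{\Lambda_h^\gamma z^\pm}_{L^2_h}^2,\qquad Y^\pm=\n{\nabla_hz^\pm}_{L^2_h}^2.
\end{equation*}
They have the regularity required in Lemma \ref{Lmax}. Their sums over the two signs are denoted by $X$, $N$ and $Y$.

For $0\leq\sigma\leq1$ we have
\begin{equation*}
L_\pm\n{\Lambda_h^\sigma z^\pm}_{L^2_h}^2=2\int L_\pm z^\pm\cdot\Lambda_h^{2\sigma}z^\pm\,dx_h-2\kappa\n{\Lambda_h^\sigma\partial_3z^\pm}_{L^2_h}^2.
\end{equation*}
We insert \eqref{els}. The pressure drops out on each plane, because $\nabla_h\cdot\Lambda_h^{2\sigma}z^\pm=0$. Moreover $D=I$ if $\nu=\eta$, and $D\geq I$ in general. Hence
\begin{equation}\label{slice}
\sumpm\Big(L_\pm\n{\Lambda_h^\sigma z^\pm}_{L^2_h}^2+2\n{\Lambda_h^{1+\sigma}z^\pm}_{L^2_h}^2\Big)\leq-2\sumpm\int(z^\mp\cdot\nabla_h)z^\pm\cdot\Lambda_h^{2\sigma}z^\pm\,dx_h.
\end{equation}

\begin{proposition}\label{P31}
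For all $x_3$ and $t\in[0,T)$, we have $X(x_3,t)\leq M^2$.
\end{proposition}

\begin{proof}
For $\sigma=0$ the right side of \eqref{slice} vanishes by incompressibility, so
\begin{equation}\label{X}
\sumpm\big(L_\pm X^\pm+2Y^\pm\big)\leq0.
\end{equation}
We conclude by Lemma \ref{Lmax} with $A=0$, together with \eqref{M}.
\end{proof}

In two dimensions one would now bound $Y$ by Gronwall's inequality, using its integrability in time. That argument fails here. For example, if $\kappa=0$, then \eqref{X} controls the integral of $Y^-$ along the characteristics of $L_-$, while the estimate of $Y^+$ would need it along those of $L_+$. As in \cite{Y}, we first gain a fraction of a derivative. This step uses the advecting field only through Proposition \ref{P31}.

\begin{proposition}\label{P32}
For all $x_3$ and $t\in[0,T)$, we have $N(x_3,t)\leq M^4\tau^{-\gamma}$.
\end{proposition}

\begin{proof}
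We take $\sigma=\gamma$ in \eqref{slice}. By Lemma \ref{Lcomm}, Proposition \ref{P31} and the choice of $\gamma$,
\begin{equation*}
2\Big\lvert\int(z^\mp\cdot\nabla_h)z^\pm\cdot\Lambda_h^{2\gamma}z^\pm\,dx_h\Big\rvert\leq2c_0\gamma M\n{\Lambda_h^{1+\gamma}z^\pm}_{L^2_h}^2=\n{\Lambda_h^{1+\gamma}z^\pm}_{L^2_h}^2.
\end{equation*}
Thus $\sumpm\big(L_\pm N^\pm+\n{\Lambda_h^{1+\gamma}z^\pm}_{L^2_h}^2\big)\leq0$, and therefore
\begin{equation*}
\sumpm L_\pm(\tau^{1+\gamma}N^\pm)\leq\sumpm\Big(2\tau^\gamma\n{\Lambda_h^\gamma z^\pm}_{L^2_h}^2-\tau^{1+\gamma}\n{\Lambda_h^{1+\gamma}z^\pm}_{L^2_h}^2\Big).
\end{equation*}
The quadratic form on the right has symbol $\lambda^\gamma(2-\lambda)\leq4$, where $\lambda=\tau\lvert\xi_h\rvert^2$. So the right side is at most $4X\leq4M^2$. At $t=0$, interpolation gives
\begin{equation*}
t_0^{\gamma}N\leq X^{1-\gamma}(t_0Y)^\gamma\leq M^2.
\end{equation*}
Since $4\Gamma\leq M^2$, Lemma \ref{Lmax} yields
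\begin{equation*}
\tau^{1+\gamma}N\leq\Gamma(M^2t_0+4M^2t)\leq M^4\tau.\qedhere
\end{equation*}
\end{proof}

The gain for each field now closes the gradient estimate for the other.

\begin{proposition}\label{P33}
For all $x_3$ and $t\in[0,T)$, we have $Y(x_3,t)\leq c(M)\tau^{-1}$. Consequently
\begin{equation}\label{L4}
\n{z(t)}_{L^\infty_vL^4_h}^4\leq\frac{c(M)}{t+t_0}\n{z(t)}_{L^\infty_vL^2_h}^2.
\end{equation}
\end{proposition}

\begin{proof}
We take $\sigma=1$ in \eqref{slice}. By Lemma \ref{Lprod}, Proposition \ref{P32} and Young's inequality,
\begin{align*}
2\Big\lvert\int(z^\mp\cdot\nabla_h)z^\pm\cdot\Delta_hz^\pm\,dx_h\Big\rvert
&\leq c(\gamma)\n{\Lambda_h^\gamma z^\mp}_{L^2_h}\n{\nabla_hz^\pm}_{L^2_h}^\gamma\n{\Delta_hz^\pm}_{L^2_h}^{2-\gamma}\\
&\leq c(\gamma)M^2\big(\tau^{-1}Y^\pm\big)^{\gamma/2}\n{\Delta_hz^\pm}_{L^2_h}^{2-\gamma}\\
&\leq2\n{\Delta_hz^\pm}_{L^2_h}^2+K\tau^{-1}Y^\pm,
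\end{align*}
where $K$ depends only on $M$. Hence $\sumpm L_\pm(\tau Y^\pm)\leq(K+1)\sumpm Y^\pm$. Adding a multiple of \eqref{X}, we find
\begin{equation*}
\sumpm L_\pm\Big(\tau Y^\pm+\frac{K+1}{2}X^\pm\Big)\leq0.
\end{equation*}
As $t_0Y\leq1$ at $t=0$, Lemma \ref{Lmax} and \eqref{M} give $\tau Y\leq(K+2)M^2$. Inequality \eqref{L4} follows from \eqref{lady}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose first that $z(0)\in H^k$ for every $k$. Lemma \ref{Lloc} provides a smooth solution on a maximal interval $[0,T^*)$. If $T^*$ were finite, we could apply the propositions with $T=T^*$. Then $\n{z}_{L^\infty_vL^4_h}$ would be bounded on $[0,T^*)$ by \eqref{L4} and Proposition \ref{P31}, contradicting Lemma \ref{Lloc}. So the solution is global.

Now let $z(0)\in H^s$ with $s\geq1$, and fix $T<\infty$. Let $z_n$ be the global smooth solution with data $e^{\Delta/n}z(0)$. This regularization increases neither the $H^s$ norm nor the $L^\infty_vL^2_h$ norm, so one value of $M$ serves for all $n$. By Lemma \ref{Lloc}, the $z_n$ are bounded in $E^s_{T_0}$ for some $T_0>0$. For $T_0\leq t<T$, \eqref{L4} gives
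\begin{equation*}
\n{z_n(t)}_{L^\infty_vL^4_h}^4\leq c(M)M^2/T_0.
\end{equation*}
By \eqref{Hs}, the $z_n$ are bounded in $E^s_T$. We apply the Lipschitz estimate of Lemma \ref{Lloc} on finitely many consecutive intervals and find that $(z_n)$ is a Cauchy sequence in $E^s_T$. Its limit solves \eqref{els} on $[0,T]$, and is unique by Lemma \ref{Lloc}. Since $T$ was arbitrary, the solution is global.

If $\nu=\eta$, then $\Gamma=2$, so $M$ may be chosen as a function of $R$ alone. The bound $Y\leq c(M)/t$ for $z_n$ passes to the limit for almost every $x_3$. Undoing the rescaling gives \eqref{smoothing}.
\end{proof}

\section{Proof of Theorem 1.2}

In this section $\Omega=\R^3$ and $\kappa=0$. We rescale so that $\nu=1$, and we assume $\lvert\eta-1\rvert\leq\frac12$, so that $D\geq\frac12I$. Constants may depend on the profile $(\bar u_0,\bar b_0)$, but not on $t$, $V$, $H$, $\epsilon$ or $\eta$.

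We first need bounds on the whole time axis. They follow from Proposition \ref{P33} and the Fourier splitting method of Schonbek and Wiegner (\cite{Sch}, \cite{Wi}), applied along characteristics.

\begin{proposition}\label{P41}
Let $\eta=1$. The solution given by Theorem \ref{T1} satisfies
\begin{equation}\label{unif}
\sup_{t\geq0}\n{z(t)}_{H^3}^2+\int_0^\infty\n{\nabla_hz}_{H^3}^2\,dt\lesssim1.
\end{equation}
\end{proposition}

\begin{proof}
Fix $x_3$ and a sign. Set $f(x_h,t)=z^\pm(x_h,x_3\mp Vt,t)$ and $v(x_h,t)=z^\mp(x_h,x_3\mp Vt,t)$. By \eqref{els} and Proposition \ref{P31},
\begin{equation*}
\partial_tf-\Delta_hf+\PP_h\dv_h(v\otimes f)=0,\qquad\n{v}_{L^2_h},\ \n{f}_{L^2_h}\leq M.
\end{equation*}
Duhamel's formula gives $\lvert\hat f(\xi,t)\rvert\leq\lvert\hat f(\xi,0)\rvert+cM^2t\lvert\xi\rvert$. Let
\begin{equation*}
\ell=\log(3+t),\qquad\omega^2=\frac{3}{2(3+t)\ell}.
\end{equation*}
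Since $\n{\Lambda_h^{-1}f(0)}_{L^2_h}\lesssim\n{\Lambda_h^{-1}z(0)}_{H^1}$, we obtain
\begin{equation*}
\int_{\lvert\xi\rvert\leq\omega}\lvert\hat f(\xi,t)\rvert^2d\xi\lesssim\omega^2+t^2\omega^4\lesssim\ell^{-2}.
\end{equation*}
The function $\phi=\n{f}_{L^2_h}^2$ satisfies $\phi'=-2\n{\nabla_hf}_{L^2_h}^2$. Therefore
\begin{equation*}
(\ell^3\phi)'=\ell^3(\phi'+2\omega^2\phi)\leq2\ell^3\omega^2\int_{\lvert\xi\rvert\leq\omega}\lvert\hat f\rvert^2d\xi\lesssim\frac{1}{3+t}.
\end{equation*}
Thus $\phi\lesssim\ell^{-2}$, uniformly in $x_3$ and in the sign. By \eqref{L4},
\begin{equation*}
\int_0^\infty\n{z}_{L^\infty_vL^4_h}^4\,dt\lesssim\int_0^\infty\frac{dt}{(t+t_0)\log^2(3+t)}\lesssim1.
\end{equation*}
Gronwall's inequality in \eqref{Hs} gives \eqref{unif}.
\end{proof}

Put $w^\pm=u_3\pm b_3$, $a^\pm=(z^\pm,w^\pm)=\bar u\pm\bar b$ and $a=(a^+,a^-)$. Then \eqref{rmhd} and \eqref{par} read
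\begin{equation}\label{a}
L_\pm a^\pm+\dv_h(z^\mp\otimes a^\pm)+(\nabla_h\pi,0)=(D\Delta_ha)^\pm.
\end{equation}

\begin{proposition}\label{P42}
There is $\delta_1>0$ such that, for $\lvert\eta-1\rvert\leq\delta_1$ and every $V\in\R$, system \eqref{a} has a global solution, and
\begin{equation}\label{abound}
\sup_{t\geq0}\big(\n{a}_{H^3}^2+\n{\Lambda_h^{-1}a}_{H^3}^2\big)+\int_0^\infty\n{a}_{H^3}^2\,dt\lesssim1.
\end{equation}
\end{proposition}

\begin{proof}
Let $\tilde z$ be the solution of Proposition \ref{P41}. By \eqref{unif}, $\int_0^\infty\tn{\tilde z}_3^4\,dt\lesssim1$. Let $z$ be the maximal solution with resistivity $\eta$ and the same data. The difference $y=z-\tilde z$ vanishes at $t=0$ and solves
\begin{multline*}
L_\pm y^\pm-(D\Delta_hy)^\pm=((D-I)\Delta_h\tilde z)^\pm\\
-\PP_h\dv_h\big(y^\mp\otimes y^\pm+\tilde z^\mp\otimes y^\pm+y^\mp\otimes\tilde z^\pm\big).
\end{multline*}
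By \eqref{tame},
\begin{multline*}
\frac{d}{dt}\n{y}_{H^3}^2+\n{\nabla_hy}_{H^3}^2\lesssim\lvert\eta-1\rvert\n{\nabla_h\tilde z}_{H^3}\n{\nabla_hy}_{H^3}\\
+\n{y}_{H^3}\n{\nabla_hy}_{H^3}^2+\tn{\tilde z}_3\n{y}_{H^3}^{1/2}\n{\nabla_hy}_{H^3}^{3/2}.
\end{multline*}
As long as $\n{y}_{H^3}$ is below a small absolute constant, Young's inequality gives
\begin{equation*}
\frac{d}{dt}\n{y}_{H^3}^2+\frac12\n{\nabla_hy}_{H^3}^2\lesssim\lvert\eta-1\rvert^2\n{\nabla_h\tilde z}_{H^3}^2+\tn{\tilde z}_3^4\n{y}_{H^3}^2,
\end{equation*}
and hence $\n{y(t)}_{H^3}^2+\int_0^t\n{\nabla_hy}_{H^3}^2\lesssim\lvert\eta-1\rvert^2$. If $\delta_1$ is small, this bound persists by continuity. So $z$ is global and satisfies \eqref{unif}.

The equation for $w$ is linear and is solved as in Lemma \ref{Lloc}. By \eqref{tame} and Young's inequality,
\begin{equation*}
\frac{d}{dt}\n{w}_{H^3}^2+\frac12\n{\nabla_hw}_{H^3}^2\lesssim\tn{z}_3^4\n{w}_{H^3}^2.
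\end{equation*}
Thus \eqref{unif} holds with $a$ in place of $z$.

Finally, we apply $\Lambda_h^{-1}$ to \eqref{a}. The transport and pressure terms become a source whose $H^3$ norm is at most $c\n{z\otimes a}_{H^3}\lesssim\n{a}_{H^3}\n{\nabla_ha}_{H^3}$. By Duhamel's formula, $\Lambda_h^{-1}a\in C([0,\infty);H^3)$, and
\begin{align*}
\frac{d}{dt}\n{\Lambda_h^{-1}a}_{H^3}^2+\n{a}_{H^3}^2&\leq c\n{a}_{H^3}\n{\nabla_ha}_{H^3}\n{\Lambda_h^{-1}a}_{H^3}\\
&\leq\frac12\n{a}_{H^3}^2+c\n{\nabla_ha}_{H^3}^2\n{\Lambda_h^{-1}a}_{H^3}^2.
\end{align*}
Gronwall's inequality gives \eqref{abound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The fields $Z^\pm=U\pm B$ satisfy
\begin{equation}\label{Z}
(\partial_t\mp H\partial_3)Z^\pm-(D\Delta Z)^\pm+\PP\dv(Z^\mp\otimes Z^\pm)=0.
\end{equation}
For $H^1$ data there is a unique maximal solution in $C([0,T^*);H^1)\cap L^2_{loc}([0,T^*);H^2)$, and its $H^1$ norm is unbounded if $T^*<\infty$. This is the classical local theory (cf. \cite{ST}), which the skew-adjoint term $H\partial_3$ does not affect.

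Let $\epsilon\leq1$ and $\lvert\eta-1\rvert\leq\delta_1$. Let $a$ be given by Proposition \ref{P42} with $V=\epsilon H$, and put $W=[a]_\epsilon$. By \eqref{a},
\begin{equation}\label{W}
(\partial_t\mp H\partial_3)W^\pm-(D\Delta W)^\pm+\dv(W^\mp\otimes W^\pm)+\nabla[\pi]_\epsilon=F^\pm-\partial_3G^\pm,
\end{equation}
where
\begin{equation*}
F^\pm=\partial_3[w^\mp a^\pm+\pi e_3]_\epsilon,\qquad G=D\partial_3W.
\end{equation*}
We have $\n{\partial_3[f]_\epsilon}_{H^1}\lesssim\sqrt\epsilon\,\n{f}_{H^2}$ and $\n{[f]_\epsilon}_{W^{1,\infty}}\lesssim\n{f}_{H^3}$. Also $H^2$ is an algebra and $\n{\pi}_{H^2}\lesssim\n{z}_{H^2}^2$. Hence \eqref{abound} gives
\begin{equation}\label{err}
\n{F}_{L^1(0,\infty;H^1)}+\n{G}_{L^2(0,\infty;H^1)}\lesssim\sqrt\epsilon,\qquad\n{W}_{L^2(0,\infty;W^{1,\infty})}\lesssim1.
\end{equation}

The field $W$ is not divergence-free. We set $q=\PP W-W$, so that $q^\pm=-\nabla\Delta^{-1}\partial_3[w^\pm]_\epsilon$. Since $\lvert\xi\rvert\geq\lvert\xi_h\rvert$,
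\begin{equation*}
\n{q}_{H^1}\leq\n{\partial_3[\Lambda_h^{-1}w]_\epsilon}_{H^1},\qquad\n{\nabla q}_{H^1}=\n{\partial_3[w]_\epsilon}_{H^1}.
\end{equation*}
Using \eqref{abound} again, we get
\begin{equation}\label{q}
\n{q}_{L^\infty(0,\infty;H^1)}+\n{\nabla q}_{L^2(0,\infty;H^1)}\lesssim\sqrt\epsilon.
\end{equation}

Let $r=Z-\PP W$ and $\rho=Z-W=r+q$. Then $r=\PP\rho$, so $\n{r(0)}_{H^1}\leq\n{\rho(0)}_{H^1}\lesssim d$. We apply $\PP$ to \eqref{W} and subtract the result from \eqref{Z}:
\begin{multline*}
(\partial_t\mp H\partial_3)r^\pm-(D\Delta r)^\pm=-\PP F^\pm+\PP\partial_3G^\pm\\
-\PP\dv\big(\rho^\mp\otimes\rho^\pm+W^\mp\otimes\rho^\pm+\rho^\mp\otimes W^\pm\big).
\end{multline*}
We take the $H^1$ inner product with $r^\pm$ and sum over the signs. The terms containing $H$ vanish. In $\R^3$,
\begin{equation*}
\n{\rho\otimes\rho}_{H^1}\lesssim\n{\rho}_{H^1}\n{\rho}_{L^\infty}\lesssim\n{\rho}_{H^1}\n{\nabla\rho}_{H^1}.
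\end{equation*}
Therefore
\begin{multline*}
\frac{d}{dt}\n{r}_{H^1}^2+\n{\nabla r}_{H^1}^2\lesssim\n{\rho}_{H^1}\big(\n{\nabla r}_{H^1}+\n{\nabla q}_{H^1}\big)\n{\nabla r}_{H^1}\\
+\big(\n{W}_{W^{1,\infty}}\n{\rho}_{H^1}+\n{G}_{H^1}\big)\n{\nabla r}_{H^1}+\n{F}_{H^1}\n{r}_{H^1}.
\end{multline*}
So there is an absolute constant $c_1>0$ such that, as long as $\n{\rho}_{H^1}\leq c_1$,
\begin{multline*}
\frac{d}{dt}\n{r}_{H^1}^2\lesssim\big(\n{W}_{W^{1,\infty}}^2+\epsilon^{-1/2}\n{F}_{H^1}\big)\n{r}_{H^1}^2\\
+\n{W}_{W^{1,\infty}}^2\n{q}_{H^1}^2+\n{\nabla q}_{H^1}^2+\n{G}_{H^1}^2+\epsilon^{1/2}\n{F}_{H^1}.
\end{multline*}
By \eqref{err} and \eqref{q}, the coefficient of $\n{r}_{H^1}^2$ has a bounded integral over $(0,\infty)$, and the last line has integral $O(\epsilon)$. Gronwall's inequality and \eqref{q} yield
\begin{equation*}
\n{\rho(t)}_{H^1}\leq C(d+\sqrt\epsilon).
\end{equation*}
Choose $\delta\leq\min\{\delta_1,\frac12\}$ so small that $\n{\rho(0)}_{H^1}\leq c_1/2$ and $C(\delta+\sqrt\delta)\leq c_1/2$. By continuity, the last estimate then holds on all of $[0,T^*)$. For fixed $\epsilon$, the field $W$ is bounded in $H^1$ uniformly in time, and hence so is $Z$. We conclude that $T^*=\infty$ and that \eqref{approx} holds.
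\end{proof}

\end{document}
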